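\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\PP{\mathcal P}
\newcommand\Sx{\mathcal S}
\newcommand\NN{\mathcal N}
\newcommand\RR{\mathcal R}
\newcommand\LL{\mathcal L}
\newcommand\HH{\mathcal H}
\newcommand\OO{\mathcal O}
\newcommand\Ob{\overline\Omega}
\newcommand\dist{\operatorname{dist}}
\newcommand\st{\operatorname{st}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Div{\operatorname{div}}
\newcommand\avg{\operatorname{avg}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Regular inversion on polyhedra]
{Regular inversion of the divergence and the exterior derivative on polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35F15, 46E35, 58A10, 65N30}
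\keywords{divergence equation, polyhedra, differential forms, compatibility conditions, Jacobian ideal}

\begin{abstract}
On a polygon, a theorem of Arnold, Scott, and Vogelius identifies the divergences of $W^{s+1,p}$ vector fields that vanish on the boundary. We solve the corresponding problem on every Lipschitz polyhedron in $\R^n$, for differential forms of every degree, with either the full or the tangential trace set to zero. The conditions on the data are necessary and sufficient, and a single linear solution operator gains one derivative for all $s\ge0$ and $1<p<\infty$. For the divergence, the conditions are given by Jacobian ideals of hyperplane arrangements. At the apex of a square pyramid their number is unbounded as $s$ grows.
\end{abstract}
\maketitle

\section{Introduction}

In the analysis of incompressible flow, of elasticity, and of their finite element approximations, one frequently needs a solution of
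\begin{equation}\label{div}
\Div u=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
with one more derivative than $f$. On a Lipschitz domain, Bogovski\u\i\ \cite{Bog} constructed such a solution for $f\in L^p$ of mean value zero. On a smooth domain the mean value remains the only obstruction in Sobolev spaces of higher order, cf.\ \cite{AG}. Corners create further obstructions. For polygons, these were determined in 1988 by Arnold, Scott, and Vogelius \cite{ASV}: the function $f\in W^{s,p}$ must vanish at the vertices when its values there are defined. They also constructed a solution operator independent of $s$ and $p$.

To our knowledge, the corresponding problem for polyhedra has remained open. Regularity theory for the Stokes system \cite{Dauge,MR} gives solutions under compatibility conditions, for example in $H^2$ on a convex polyhedron, but only in a range of $s$ limited by the edge and vertex singularities. The potential operators of Mitrea, Mitrea, and Monniaux \cite{MMM} and Costabel and McIntosh \cite{CM} apply to the whole de Rham complex. For large $s$, however, they either impose no boundary condition or require data that can be extended by zero without loss of smoothness. The higher order results of \cite{PS}, and the recent ones of \cite{GGS,Licht} for nonsmooth domains, are of the same two kinds.

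In this paper we characterize, on any Lipschitz polyhedron $\Omega\subset\R^n$ and for all $s\ge0$ and $1<p<\infty$, the forms $du$ with $u\in W^{s+1,p}$ of vanishing full or tangential trace. We construct one right inverse of $d$ for all of these spaces. For \eqref{div}, the condition on a face is that the jets of $f$ belong to the Jacobian ideal of the boundary hyperplanes meeting there. Vanishing on the edges, which is the obvious analog of the planar condition, is sufficient on a tetrahedron or a cube but not on a square pyramid. We also determine exactly when the range of the divergence is closed.

The proof uses several known techniques. We blend local approximations and then restore commutation with $d$ by integrating along segments that stay in the faces, as Falk and Winther \cite{FW} do for cochain extensions on a simplex; patching of this kind goes back to Weil \cite{Weil}. The description of compatibility conditions by polynomials is familiar from trace theory, cf.\ \cite{BDM}, and arrangements are used in \cite{CK} to describe polynomial fields tangent to a polytope. Independence of $s$ comes from Grauert's method of dividing power series \cite{Grauert}.

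Section~\ref{sec:prelim} fixes the notation and states the main results, which are made explicit for the divergence in Section~\ref{sec:div}. In Section~\ref{sec:approx} we relate the compatibility conditions to local polynomial approximation and prove their necessity. The division and homotopy operators are constructed in Section~\ref{sec:local}, and in Section~\ref{sec:R} they are assembled into the solution operator.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain that lies locally on one side of a Lipschitz graph and whose closure has a finite simplicial triangulation, which we fix. We denote by $\Sx$ the set of closed simplices of the triangulation contained in $\partial\Omega$, and put $c(\sigma)=n-\dim\sigma$. The elements of $\Sx$ with $c(\sigma)=1$ are called facets. On a vertex, integration means evaluation.

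For a vertex $v$, let $\lambda_v$ be the piecewise linear hat function. We extend these functions to $\R^n$ with a common Lipschitz constant $\ell$, and set
\[
h_0=\frac1{36(n+1)\ell},\qquad h_j=2^{-j}h_0\quad(j\ge-1).
\]
The carrier of $x\in\Ob$ is the simplex spanned by the $v$ with $\lambda_v(x)>0$. The star $\st\sigma$ is the set of $x\in\Ob$ whose carrier contains $\sigma$. A simplex that meets $\st\sigma$ therefore contains $\sigma$. We write $\delta(x)=\dist(x,\partial\Omega)$ and $\Omega_h=\{x\in\Ob:\delta(x)<h\}$.

Throughout, $s\ge0$ and $1<p<\infty$. The space of $k$ forms on $\Omega$ with coefficients in the Sobolev--Slobodeckij space is $W^{s,p}\Lambda^k$, with norm $\|\cdot\|_{s,p}$. The space of polynomial $k$ forms is $\PP\Lambda^k$, and smooth means smooth up to the boundary. The constants implied by $\lesssim$ never depend on the forms being estimated, on the scales $h$ and $h_j$, or on points of $\R^n$.

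For each facet $\tau$ we choose one of two boundary operators. Either $\gamma_\tau u=u$ (the Dirichlet condition), or $\gamma_\tau u$ is the restriction of $u$ to vectors tangent to $\tau$ (the tangential condition). A form is \emph{admissible} if $\gamma_\tau u=0$ on $\tau$ for every facet $\tau$. If $f$ is the exterior derivative of an admissible $(k-1)$ form, Stokes' theorem gives
\begin{equation}\label{global}
\int_\Omega f\wedge w=0\quad\text{for all smooth closed $(n-k)$ forms }w.
\end{equation}
For $k=n$ this says that $\int_\Omega f=0$. In general it implies that the extension of $f$ by zero is closed in $\R^n$.

\subsection{Polynomial forms}
For $\sigma\in\Sx$, define
\begin{align*}
V^k_\sigma&=\{P\in\PP\Lambda^k:\gamma_\tau P=0\text{ on }\tau\text{ for all facets }\tau\supset\sigma\},\\
I^k_\sigma&=V^k_\sigma+dV^{k-1}_\sigma .
\end{align*}
We often omit the degree. By the Leibniz rule, $I_\sigma$ is closed under exterior multiplication by polynomial forms, and it is clearly closed under $d$. If $\sigma\subset\tau$, then $I_\sigma\subset I_\tau$. Both $V_\sigma$ and $I_\sigma$ are invariant under translations parallel to $\sigma$ and dilations about points of $\sigma$.

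Choose orthogonal coordinates $(y,z)$, $y\in\R^{c(\sigma)}$, with origin in $\sigma$ and $\sigma\subset\{y=0\}$. Let $\HH_{\sigma,\nu}$ be the space of $k$ forms whose coefficients are homogeneous polynomials of degree $\nu$ in $y$ alone. We define $(L_{\sigma,\nu}f)(x)$ to be the class of the polynomial form
\[
y\mapsto\sum_{|\alpha|=\nu}\frac{y^\alpha}{\alpha!}\,\partial_y^\alpha f(x)
\]
in the finite dimensional space $\HH_{\sigma,\nu}/(\HH_{\sigma,\nu}\cap I_\sigma)$. Thus $L_{\sigma,\nu}$ is a homogeneous differential operator of order $\nu$ with constant coefficients, computable by linear algebra.

\begin{lem}\label{lem:poly}
A polynomial form $P$ belongs to $I_\sigma$ if and only if $L_{\sigma,\nu}P=0$ on $\sigma$ for all $\nu\ge0$.
\end{lem}
\begin{proof}
Write $P=\sum z^\beta P_{\nu,\beta}$ with $P_{\nu,\beta}\in\HH_{\sigma,\nu}$. The stated condition means that every $P_{\nu,\beta}$ is in $I_\sigma$, which implies $P\in I_\sigma$. Conversely, translation invariance shows that $I_\sigma$ is invariant under $\partial_z$. With $P$, it therefore contains $P(y,0)=\sum_\beta(-z)^\beta\partial_z^\beta P/\beta!$ and, by dilation invariance, the homogeneous parts of this form. Apply this to each $\partial_z^\beta P$.
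\end{proof}

Let $I_\sigma^+$ be the intersection of the $I_\tau$ with $\tau\in\Sx$, $\tau\supsetneq\sigma$; for a facet, $I_\sigma^+=\PP\Lambda^k$. We call the pair $(\sigma,\nu)$ \emph{essential} if $\HH_{\sigma,\nu}\cap I_\sigma^+\not\subset I_\sigma$. The argument above shows that $I_\sigma^+$ also contains the components $P_{\nu,\beta}$ of its elements. Hence, if $(\sigma,\nu)$ is not essential, then $L_{\sigma,\nu}P=0$ on $\sigma$ for all $P\in I_\sigma^+$.

\subsection{The main results}
Let $B$ be a homogeneous differential operator of order $\nu\ge0$ with constant coefficients, let $\sigma\in\Sx$ and $c=c(\sigma)$, and let $f\in W^{s,p}\Lambda^k$. We measure the failure of $Bf$ to vanish on $\sigma$ by a number $|f|_{B,\sigma}\in[0,\infty]$, depending on $s$ and $p$.
\begin{itemize}
\item If $\nu<s-c/p$, then $Bf$ has a trace in $L^p(\sigma)$. We set $|f|_{B,\sigma}=0$ if this trace vanishes, and $|f|_{B,\sigma}=\infty$ otherwise.
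\item If $\nu=s-c/p$, we set $|f|_{B,\sigma}^p=\int_\Omega|Bf|^p\dist(x,\sigma)^{-c}\,dx$.
\item If $\nu>s-c/p$, we set $|f|_{B,\sigma}=0$.
\end{itemize}
Define
\begin{equation}\label{norm}
\tn f_{s,p}=\|f\|_{s,p}+\sum_{\sigma\in\Sx}\sum_{\nu\ge0}|f|_{L_{\sigma,\nu},\sigma},
\end{equation}
and let $X^{s,p}\Lambda^k$ be the space of $f\in W^{s,p}\Lambda^k$ that satisfy \eqref{global} and $\tn f_{s,p}<\infty$.

\begin{thm}\label{thm:main}
Let $1\le k\le n$. There is a linear operator $\RR$, independent of $s$ and $p$, such that the following hold for all $s\ge0$ and $1<p<\infty$.
\begin{itemize}
\item[i)] If $u\in W^{s+1,p}\Lambda^{k-1}$ is admissible, then $du\in X^{s,p}\Lambda^k$ and $\tn{du}_{s,p}\lesssim\|u\|_{s+1,p}$.
\item[ii)] If $f\in X^{s,p}\Lambda^k$, then $\RR f$ is admissible, $d\RR f=f$, and $\|\RR f\|_{s+1,p}\lesssim\tn f_{s,p}$.
\end{itemize}
Restricting the sum in \eqref{norm} to the essential pairs gives the same space, with an equivalent norm.
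\end{thm}

\begin{thm}\label{thm:closed}
If no essential pair satisfies $\nu=s-c(\sigma)/p$, then the range $X^{s,p}\Lambda^k$ is closed in $W^{s,p}\Lambda^k$, and $\|\RR f\|_{s+1,p}\lesssim\|f\|_{s,p}$ on it. For $k=n$, this condition is also necessary for the range to be closed.
\end{thm}

\subsection{Some consequences}
Inhomogeneous boundary values, given as the trace of $g\in W^{s+1,p}\Lambda^{k-1}$, are covered by applying Theorem~\ref{thm:main} to $f-dg$. Since $\RR$ does not depend on $s$, the solution $\RR f$ is smooth whenever $f$ is smooth and satisfies all the conditions. Furthermore, $u\mapsto u-\RR du$ projects the admissible forms onto the closed ones, and is bounded in all the spaces $W^{s+1,p}$. In particular, this gives such a projection onto the divergence free fields that vanish on $\partial\Omega$.

For the tangential condition, the faces of lower dimension contribute nothing.

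\begin{cor}\label{cor:tang}
Suppose that every facet carries the tangential condition, and that $s\ne1/p$ or $k=n$. Then every $f\in W^{s,p}\Lambda^k$ satisfying \eqref{global} is of the form $du$, where $u$ has vanishing tangential trace and $\|u\|_{s+1,p}\lesssim\|f\|_{s,p}$.
\end{cor}
\begin{proof}
Restriction to a hyperplane commutes with $d$, so $I_\sigma=V_\sigma$. The only pairs that can be essential are then $(\tau,0)$ with $\tau$ a facet, and $L_{\tau,0}$ can be identified with $\gamma_\tau$. This operator is zero if $k=n$, and it imposes no condition if $s<1/p$. If $s>1/p$, use $w=d(\chi(y/\epsilon)\psi)$ in \eqref{global}, where $\chi$ is a cutoff function equal to one near zero and $\psi$ is supported near an interior point of $\tau$. Letting $\epsilon\to0$ gives $\int_\tau f\wedge\psi=0$, so $\gamma_\tau f=0$ on $\tau$.
\end{proof}

\section{The case of the divergence}\label{sec:div}
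In this section $k=n$ and every facet carries the Dirichlet condition, so that the problem is \eqref{div}. For $\sigma\in\Sx$, choose an affine equation for each of the distinct hyperplanes spanned by facets containing $\sigma$, and let $Q=Q_\sigma$ be their product. Then $V_\sigma$ consists of the multiples of $Q$. Since $\Div(Qw)=w\cdot\nabla Q+Q\Div w$, and since Euler's identity puts $Q$ in the ideal generated by its derivatives, we find
\begin{equation}\label{jac}
I^n_\sigma=(\partial_1Q_\sigma,\dots,\partial_nQ_\sigma).
\end{equation}
This is the Jacobian ideal of the arrangement.

For one hyperplane, \eqref{jac} is the whole ring. For two, it is the ideal of their intersection. When $n=2$ we therefore recover the vertex conditions of \cite{ASV}. When $n=3$, an edge of $\Sx$ will be called true if its two facets are not coplanar, and Theorem~\ref{thm:main} reads as follows.

\begin{cor}\label{cor:3d}
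Let $n=3$ and $f\in W^{s,p}(\Omega)$. Problem \eqref{div} has a solution in $W^{s+1,p}$ if and only if $\int_\Omega f=0$ and the following conditions hold.
\begin{itemize}
\item[i)] For each true edge $e$, we have $f=0$ on $e$ if $s>2/p$, and $\int_\Omega|f|^p\dist(x,e)^{-2}\,dx<\infty$ if $s=2/p$.
\item[ii)] For each boundary vertex $v$, the Taylor terms of $f$ at $v$ of degree less than $s-3/p$ belong to the Jacobian ideal of $Q_v$. If $\nu=s-3/p$ is a nonnegative integer, then also $\int_\Omega|L_{v,\nu}f|^p|x-v|^{-3}\,dx<\infty$.
\end{itemize}
\end{cor}

By Theorem~\ref{thm:closed}, the range in three dimensions is closed in $H^m$ for every integer $m\ge2$.

For a simple convex polytope in $\R^n$, such as a simplex or a cube, $Q_\sigma=y_1\cdots y_m$ in suitable affine coordinates. The monomials $Q_\sigma/y_i$ generate the ideal of polynomials vanishing on all the sets $\{y_i=y_j=0\}$, $i\ne j$. Consequently, the only essential local condition is that $f$ vanish on the faces of codimension two.

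The situation is different at a convex vertex $v$ in $\R^3$ where $m\ge4$ faces meet. The planes of two nonadjacent faces intersect in a line that contains no edge, and every element of \eqref{jac} vanishes on this line. In each degree $\nu\ge m$ there is a product of linear factors that vanishes on the $m$ edges but not on this line. All the pairs $(v,\nu)$ with $\nu\ge m$ are therefore essential, and the range fails to be closed for each of the exponents $s=\nu+3/p$.

As an example, consider the apex of the pyramid $\{\max(|x_1|,|x_2|)<x_3<1\}$. With $q_i=x_3^2-x_i^2$, we have $Q=q_1q_2$, and the Jacobian ideal is
\[
J=\big(x_1q_2,\ x_2q_1,\ x_3(q_1+q_2)\big).
\]
We claim that a polynomial $f$ vanishing on the four lateral edges belongs to $J$ exactly when
\begin{equation}\label{pyr}
\partial_1^\nu f(0)=\partial_2^\nu f(0)=0\quad(\nu\ge2),\qquad
\partial_3(\partial_1^2-\partial_2^2)f(0)=0 .
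\end{equation}
Necessity is seen from the generators. Conversely, reduction modulo $x_i^2=x_3^2$ shows that $f=aq_1+bq_2$. The first conditions in \eqref{pyr} give $a\in(x_2,x_3)$ and $b\in(x_1,x_3)$, so $f\in J+(w)$ with $w=x_3q_2$. Modulo $J$ we have $x_1w\equiv0$, $x_2w\equiv-x_2x_3q_1\equiv0$, and $x_3w=Q+x_1^2q_2\equiv0$. Thus $f\in J+\R w$, and the last condition removes the multiple of $w$.

For instance, $f=(x_1^2-x_2^2)(1-x_3)$ has mean value zero and vanishes on all eight edges. Nevertheless, \eqref{div} has a solution in $H^t$, $t\ge1$, if and only if $t<9/2$.

\section{The approximations $F_j$ and their properties}\label{sec:approx}
Let $f\in W^{s,p}\Lambda^k$, and let $F$ be its componentwise Stein extension to $\R^n$ \cite{Stein}. This extension is linear, independent of $s$ and $p$, and bounded in all the norms $\|\cdot\|_{s,p}$. Fix a real function $\varphi$ whose Fourier transform is in $C_c^\infty$ and equals one near the origin. With $\varphi_h=h^{-n}\varphi(\cdot/h)$, put
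\[
F_j=\varphi_{h_j}*F\quad(j\ge0),\qquad F_{-1}=0,\qquad\Delta_jF=F_j-F_{j-1}.
\]
These forms have entire coefficients. For any such form $H$ and any $R\ge1$, we write
\[
[H]_{j,R}(x)=\sup\{|H(\zeta)|:\zeta\in\C^n,\ |\zeta-x|\le Rh_j\}.
\]

Let $M$ be the Hardy--Littlewood maximal function of $\sup_jh_j^{-s}|\Delta_jF|$. The embedding of $W^{s,p}(\R^n)$ in the Triebel--Lizorkin space $F^s_{p,\infty}$ \cite{Triebel} and the maximal theorem give $\|M\|_{L^p(\R^n)}\lesssim\|f\|_{s,p}$. We have $\Delta_jF=\psi_{h_j}*\Delta_jF$ for a fixed $\psi$ with $\hat\psi\in C_c^\infty$. Since $|\partial^\alpha\psi(x+\zeta)|\lesssim(1+|x|)^{-n-1}$ for $x\in\R^n$ and $|\zeta|\le R$, it follows that
\begin{equation}\label{max}
[\partial^\alpha\Delta_jF]_{j,R}(x)\lesssim h_j^{s-|\alpha|}M(x),\qquad x\in\R^n .
\end{equation}
Summing over the finer scales, we obtain almost everywhere
\begin{equation}\label{tail}
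|\partial^\alpha(F-F_j)|\lesssim h_j^{s-|\alpha|}M,\qquad|\alpha|<s .
\end{equation}

For $\sigma\in\Sx$, $c=c(\sigma)$, and a sequence of functions $a_j$ on $\sigma$, define
\[
N_\sigma^t(a_j)=\Big(\sum_{j\ge0}h_j^{c-tp}\int_\sigma|a_j|^p\Big)^{1/p}.
\]
The first estimate uses a standard device of trace theory, cf.\ \cite{FJ}.

\begin{lem}\label{lem:N}
For all $\alpha$ and $R$, we have $N_\sigma^{s-|\alpha|}([\partial^\alpha\Delta_jF]_{j,R})\lesssim\|f\|_{s,p}$. If $|\alpha|>s-c/p$, the same bound holds with $F_j$ in place of $\Delta_jF$.
\end{lem}
\begin{proof}
By \eqref{max} with $R+1$ in place of $R$,
\[
[\partial^\alpha\Delta_jF]_{j,R}(0,z)\lesssim h_j^{s-|\alpha|}M(y,z),\qquad h_j/2<|y|\le h_j .
\]
These shells are disjoint and have measure comparable to $h_j^c$. Taking $p$th powers, integrating, and summing gives the first bound. For the second, use
\[
[\partial^\alpha F_j]_{j,R}\le\sum_{i\le j}[\partial^\alpha\Delta_iF]_{i,R}.
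\]
The weights at levels $j$ and $i$ have ratio $2^{-(j-i)\theta}$, where $\theta=|\alpha|-s+c/p>0$, so Young's inequality for sequences applies.
\end{proof}

The three cases in the definition of $|f|_{B,\sigma}$ can now be treated together.

\begin{lem}\label{lem:trace}
If $B$ is homogeneous of order $\nu$ with constant coefficients, then $\|f\|_{s,p}+|f|_{B,\sigma}$ and $\|f\|_{s,p}+N_\sigma^{s-\nu}(BF_j)$ are comparable, the value $\infty$ being allowed.
\end{lem}
\begin{proof}
For $\nu>s-c/p$ this follows from Lemma~\ref{lem:N}. If $\nu<s-c/p$, then $BF_j$ converges in $L^p(\sigma)$ to the trace $g$ of $Bf$, and $g-BF_j=\sum_{i>j}B\Delta_iF$. Lemma~\ref{lem:N} and Young's inequality give $N_\sigma^{s-\nu}(g-BF_j)\lesssim\|f\|_{s,p}$. For the constant sequence $g$, the quantity $N_\sigma^{s-\nu}(g)$ is zero if $g=0$ and infinite otherwise, which proves this case.

Let $\nu=s-c/p$, and put $b_j=h_j[\nabla BF_j]_{j,2}$. By Lemma~\ref{lem:N}, $\sum_j\int_\sigma b_j^p\lesssim\|f\|_{s,p}^p$. By \eqref{tail},
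\begin{equation}\label{pair}
|BF(x)-BF_j(x')|\lesssim h_j^{c/p}M(x)+b_j(x')
\end{equation}
for $x'\in\sigma$ and almost every $x$ with $|x-x'|\le2h_j$. Set
\[
O_j=\{x\in\Omega:\kappa h_j\le\dist(x,\sigma)\le h_j\}.
\]
Since $\Omega$ is Lipschitz, we can fix $\kappa\in(0,1/2]$ so that $O_j\cap B(x',h_j)$ contains a ball of radius $\kappa h_j$ for all $x'\in\sigma$ and $j\ge0$.

Consider the pairs $(x,x')\in O_j\times\sigma$ with $|x-x'|\le2h_j$. The sections of this set have measure comparable to $h_j^n$ for fixed $x'$, and to $h_j^{n-c}$ for fixed $x$. Integrating the $p$th power of \eqref{pair} over it, we find that each of
\[
h_j^{-c}\int_{O_j}|Bf|^p\qquad\text{and}\qquad\int_\sigma|BF_j|^p
\]
is bounded by a constant times the sum of the other and $\int_{O_j}M^p+\int_\sigma b_j^p$. The sets $O_j$ have bounded overlap and cover the points of $\Omega$ within distance $h_0$ of $\sigma$. Summation over $j$ gives the result.
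\end{proof}

For a subspace $\NN\subset\PP\Lambda^k$, we define the local approximation error
\[
e_{j,R}(\NN)(x)=\inf_{P\in\NN}[F_j-P]_{j,R}(x).
\]
The next result transfers implications between conditions from polynomials to Sobolev spaces.

\begin{prop}\label{prop:transfer}
Let $\sigma\in\Sx$. Let $B_i$ be homogeneous operators with constant coefficients, finitely many of each order, and let $\tau_i\in\Sx$ contain $\sigma$. Put
\[
\NN=\{P\in\PP\Lambda^k:B_iP=0\text{ on }\tau_i\text{ for all }i\},\qquad
A=\|f\|_{s,p}+\sum_i|f|_{B_i,\tau_i}.
\]
\begin{itemize}
\item[i)] For every $R$, we have $N^s_\sigma(e_{j,R}(\NN))\lesssim A$.
\item[ii)] If $B$ is homogeneous with constant coefficients and $BP=0$ on $\sigma$ for all $P\in\NN$, then $|f|_{B,\sigma}\lesssim A$.
\end{itemize}
\end{prop}
\begin{proof}
Fix an integer $m>s$, and let $\nu_i$ be the order of $B_i$. For $x\in\sigma$ and polynomial forms $P$ of degree at most $m$,
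\begin{equation}\label{equiv}
\inf_{P'\in\NN}[P-P']_{j,R}(x)\lesssim\sum_{\nu_i\le m}h_j^{\nu_i}\big(\avg_{\tau_i\cap B(x,h_j)}|B_iP|^p\big)^{1/p},
\end{equation}
where $\avg$ denotes the mean value. To see this, restrict $P'$ to degree at most $m$, and first replace each $\tau_i$ by its affine hull. After moving $x$ to the origin and scaling, the two sides are seminorms on a finite dimensional space, independent of $x$ and $j$, with the same kernel. The replacement changes the averages only by bounded factors, because $\tau_i\cap B(x,h_j)$ contains a ball of the affine hull with radius comparable to $h_j$.

Apply \eqref{equiv} to the Taylor polynomial of $F_j$ at $x$ of degree $m$. Estimating the remainder, we get
\[
e_{j,R}(\NN)(x)\lesssim h_j^{m+1}[\nabla^{m+1}F_j]_{j,R}(x)
+\sum_{\nu_i\le m}h_j^{\nu_i}\big(\avg_{\tau_i\cap B(x,h_j)}|B_iF_j|^p\big)^{1/p}.
\]
The first term is controlled by Lemma~\ref{lem:N}. For $\tau\supset\sigma$, Fubini's theorem gives
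\[
h_j^{c(\sigma)}\int_\sigma\avg_{\tau\cap B(x,h_j)}|g|^p\,dx\lesssim h_j^{c(\tau)}\int_\tau|g|^p .
\]
The other terms therefore contribute at most a constant times $\sum_{\nu_i\le m}N_{\tau_i}^{s-\nu_i}(B_iF_j)$, and i) follows from Lemma~\ref{lem:trace}.

If $B$ is as in ii) and has order $\nu$, then $BF_j=B(F_j-P)$ on $\sigma$ for every $P\in\NN$. Cauchy's estimates give $|BF_j|\lesssim h_j^{-\nu}e_{j,1}(\NN)$ on $\sigma$. Now apply i) and Lemma~\ref{lem:trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for part ii)]
Apply Proposition~\ref{prop:transfer} ii) to $u$, with $s+1$ in place of $s$ and with the operators $\gamma_\tau$ on the facets $\tau\supset\sigma$. Then $\NN=V_\sigma^{k-1}$, and $A=\|u\|_{s+1,p}$ because $s+1>1/p$. By Lemma~\ref{lem:poly}, we may take $B=L_{\sigma,\nu}d$. This gives $|du|_{L_{\sigma,\nu},\sigma}\lesssim\|u\|_{s+1,p}$, which proves i).

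If $(\sigma,\nu)$ is not essential, apply the same result to $f$, with all the operators $L_{\tau,\mu}$ for $\tau\supsetneq\sigma$. Then $\NN=I_\sigma^+$, and we may take $B=L_{\sigma,\nu}$. Induction on $c(\sigma)$ removes all such pairs from \eqref{norm}.
\end{proof}

\section{The operators $\Pi$ and $K_h$ and their properties}\label{sec:local}
\subsection{Division}
A projection of $F_j$ onto polynomials of a fixed degree would limit the range of $s$. We therefore divide entire functions, by the method of \cite{Grauert}. Let $\OO\Lambda^k$ be the space of $k$ forms whose coefficients are entire and real on $\R^n$, with locally uniform convergence on $\C^n$.

\begin{lem}\label{lem:division}
Let $\NN$ be a submodule of $\PP\Lambda^k$. There are finitely many $G_i\in\NN$ and continuous linear maps $q_i:\OO\Lambda^k\to\OO\Lambda^0$ such that $\Pi H=\sum_iq_i(H)G_i$ is a projection onto the closure $\overline\NN$.
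\end{lem}
\begin{proof}
Let $\{e_a\}$ be a basis of the constant $k$ forms. Order the monomials $x^\alpha e_a$ lexicographically by $(a,\alpha_1,\dots,\alpha_n)$; this is a well-ordering. Choose a Gr\"obner basis $\{G_i\}$ of $\NN$ with leading monomials $m_i$ and leading coefficients one \cite[Chapter 15]{Eis}. Thus the leading monomial of every nonzero element of $\NN$ is divisible by some $m_i$.

We define linear maps $a_i$, $\Theta$, and $r$ by their values on a monomial $m$. If $m$ is divisible by some $m_i$, take the first such $i$ and set $a_i(m)=m/m_i$ and $\Theta m=m-(m/m_i)G_i$. Otherwise set $r(m)=m$. All values not specified are zero. Then
\[
H=\sum_ia_i(H)G_i+\Theta H+r(H).
\]

Consider the norms $\|\sum c_{\alpha,a}x^\alpha e_a\|=\sum|c_{\alpha,a}|\rho^\alpha\omega_a$. By choosing $\rho_n,\dots,\rho_1$ and then $\omega_1,\omega_2,\dots$ successively large, we achieve $\|G_i-m_i\|\le\frac12\|m_i\|$ for all $i$, with all the radii exceeding any given number. The norms with this property define the topology of $\OO\Lambda^k$. In each of them $\|\Theta\|\le\frac12$, and $a_i$ and $r$ are bounded. Hence $q_i=a_i\sum_{l\ge0}\Theta^l$ is continuous, and $H-\Pi H=r(\sum_l\Theta^lH)$.

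If $H$ is a polynomial, the series terminates, since $\Theta$ lowers leading monomials. So $\Pi H\in\NN$. If $H\in\NN$, then $H-\Pi H$ is an element of $\NN$ with no monomial divisible by an $m_i$, and is therefore zero. The lemma follows by continuity and the density of polynomials.
\end{proof}

For $x_0\in\sigma$ and $h>0$, the substitution $H\mapsto H(x_0+h\,\cdot)$ in the coefficients maps $I_\sigma^k$ onto a module independent of $x_0$ and $h$. We apply Lemma~\ref{lem:division} to this module and transform back. For $h=h_j$ this gives a projection $\Pi_{\sigma,x_0,j}$ onto $\overline{I_\sigma^k}$. For each $R$ there is an $R'$, independent of $x_0$ and $j$, such that
\begin{equation}\label{Pi}
[\Pi_{\sigma,x_0,j}H]_{j,R}(x_0)\lesssim[H]_{j,R'}(x_0).
\end{equation}

\begin{lem}\label{lem:split}
Let $x_0\in\sigma\in\Sx$, and let $\chi\in C_c^\infty(B(x_0,Rh_j))$ satisfy $\Ob\cap\supp\chi\subset\st\sigma$ and $|\partial^\alpha\chi|\lesssim h_j^{-|\alpha|}$ for all $\alpha$. For $H\in\overline{I_\sigma^k}$, we can write $\chi H=a+db$, where $a$ and $b$ are smooth, admissible, supported in $\supp\chi$, and linear in $H$. For some $R'$ depending on $R$, and all $\alpha$,
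\[
h_j^{|\alpha|}|\partial^\alpha a|+h_j^{|\alpha|-1}|\partial^\alpha b|\lesssim[H]_{j,R'}(x_0).
\]
\end{lem}
\begin{proof}
Decompose each generator of the fixed module, once and for all, according to the definition of $I_\sigma$. After transforming back, the generators take the form $G_i'+h_j\,dG_i''$, with $G_i'\in V_\sigma^k$ and $G_i''\in V_\sigma^{k-1}$. Let $\psi_i$ be $\chi$ times the transformed coefficient $q_i(H)$, and set
\[
a=\sum_i(\psi_iG_i'-h_j\,d\psi_i\wedge G_i''),\qquad b=h_j\sum_i\psi_iG_i''.
\]
Then $\chi H=a+db$. The bounds follow by scaling, the continuity of the $q_i$, and Cauchy's estimates. Every facet that meets $\supp\chi$ contains $\sigma$, so $a$ and $b$ are admissible.
\end{proof}

\subsection{A homotopy that preserves the faces}
We next collapse a boundary layer onto $\partial\Omega$ by discarding small barycentric coordinates.

\begin{lem}\label{lem:K}
There are a constant $C_0$ and, for $0<h\le h_0$, linear operators $K_h$ from smooth $k$ forms to smooth $(k-1)$ forms on $\Ob$ such that
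\begin{equation}\label{Kbound}
|\partial^\alpha K_ha(x)|\lesssim\sum_{|\beta|\le|\alpha|}h^{1+|\beta|-|\alpha|}
\sup_{x'\in\Ob,\ |x'-x|\le C_0h}|\partial^\beta a(x')| .
\end{equation}
If $a$ is admissible, then so is $K_ha$, and $dK_ha+K_hda=a$ on $\Omega_h$.
\end{lem}
\begin{proof}
Let $\mu_v$ be the convolution of $\max(\lambda_v-2\ell h,0)$ with a standard nonnegative mollifier of radius $h$. On $\Ob$ we have $|\mu_v-\lambda_v|\le3\ell h$, and hence $\sum_v\mu_v\ge\frac12$. Also $|\partial^\alpha\mu_v|\lesssim h^{1-|\alpha|}$ for $|\alpha|\ge1$. The map
\[
\Phi(x)=\sum_v\mu_v(x)\,v\Big/\sum_v\mu_v(x)
\]
is therefore smooth near $\Ob$. Since $x=\sum_v\lambda_v(x)v$, it satisfies $|\Phi(x)-x|\le C_0h$ and $|\partial^\alpha(\Phi(x)-x)|\lesssim h^{1-|\alpha|}$ on $\Ob$.

If $\mu_v(x)>0$, then $\lambda_v>0$ at all points within distance $h$ of $x$. Consequently,
\begin{equation}\label{carrier}
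\Phi(x)\text{ lies in the carrier of }x'\quad\text{if }x,x'\in\Ob,\ |x-x'|\le h .
\end{equation}
Taking $x'=x$, we see that $\Phi_t(x)=x+t(\Phi(x)-x)$, $0\le t\le1$, maps every simplex into itself. Define
\[
(K_ha)_x(w_1,\dots,w_{k-1})=-\int_0^1a_{\Phi_t(x)}\big(\Phi(x)-x,D\Phi_tw_1,\dots,D\Phi_tw_{k-1}\big)\,dt .
\]
The chain rule gives \eqref{Kbound}. If $x$ lies in a facet $\tau$, then so does $\Phi_t(x)$, the vector $\Phi(x)-x$ is tangent to $\tau$, and $D\Phi_t$ preserves vectors tangent to $\tau$. Hence $K_h$ preserves both kinds of boundary condition.

The homotopy formula reads $dK_ha+K_hda=a-\Phi^*a$. By \eqref{carrier}, $\Phi$ maps a relative neighborhood of any point of $\Omega_h$ into a single facet. Thus $\Phi^*a=0$ on $\Omega_h$ when $a$ is admissible.
\end{proof}

\subsection{Sequences of boundary layers}
For a continuous form $w$ on $\Ob$, let $\|w\|_{(h)}$ be the $L^p(\R^n)$ norm of
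\[
x\mapsto\sup\{|w(x')|:x'\in\Ob,\ |x'-x|\le h\},
\]
where the supremum over the empty set is zero. Replacing $h$ by a fixed multiple gives a uniformly equivalent norm. For $t\in\R$ and smooth forms $w_j$, $j\ge0$, we write $(w_j)\in\LL^t(A)$ if $w_j$ vanishes outside $\Omega_{Ch_j}$ for a fixed $C$, and
\[
\sum_{j\ge0}h_j^{(|\alpha|-t)p}\|\partial^\alpha w_j\|_{(h_j)}^p\lesssim A^p\quad\text{for every }\alpha .
\]

\begin{lem}\label{lem:sum}
If $t>0$ and $(w_j)\in\LL^t(A)$, then $\sum_jw_j$ converges in $W^{t,p}$ and $\|\sum_jw_j\|_{t,p}\lesssim A$.
\end{lem}
\begin{proof}
If $t$ is not an integer, take an integer $m>t$. Then $W^{t,p}=(L^p,W^{m,p})_{t/m,p}$, and the assertion is the $J$-method of real interpolation \cite[Chapter 3]{BL}, applied with the parameters $h_j^m$.

If $t$ is an integer, only the derivatives with $|\alpha|=t$ need attention. The set $\Omega_{Ch_i}\cap B(x,h_j)$ has measure $\lesssim h_ih_j^{n-1}$. On $D_i=\Omega_{Ch_i}\setminus\Omega_{Ch_{i+1}}$ only the terms with $j\le i$ contribute, so
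\[
\Big\|\sum_j|\partial^\alpha w_j|\Big\|_{L^p(D_i)}\lesssim\sum_{j\le i}2^{-(i-j)/p}\|\partial^\alpha w_j\|_{(h_j)} .
\]
Young's inequality and dominated convergence complete the argument.
\end{proof}

\begin{lem}\label{lem:prim}
Let $(a_j)\in\LL^t(A)$ and $(b_j)\in\LL^{t+1}(A)$ consist of admissible forms. Suppose that $a_j+db_j$ is closed on $\Omega_{\epsilon h_j}$, where $0<\epsilon\le1$, and put $\epsilon'=\epsilon/(1+C_0)$. Then the forms $v_j=K_{\epsilon'h_j}a_j+b_j$ are admissible, $(v_j)\in\LL^{t+1}(A)$, and $dv_j=a_j+db_j$ on $\Omega_{\epsilon'h_j}$.
\end{lem}
\begin{proof}
We have $da_j=0$ on $\Omega_{\epsilon h_j}$, so \eqref{Kbound} gives $K_{\epsilon'h_j}da_j=0$ on $\Omega_{\epsilon'h_j}$. All the assertions now follow from Lemma~\ref{lem:K}.
\end{proof}

\section{The operator $\RR$}\label{sec:R}
Let $\widetilde W^{s,p}$ denote the forms in $W^{s,p}(\R^n)$ supported in $\Ob$, identified with their restrictions to $\Omega$. The solution operator has two parts. The first removes the boundary jets of the data.

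\begin{prop}\label{prop:U}
There is a linear operator $U$, independent of $s$ and $p$, such that for $f\in X^{s,p}\Lambda^k$ the form $Uf$ is admissible, $f-dUf\in\widetilde W^{s,p}$, and
\[
\|Uf\|_{s+1,p}+\|f-dUf\|_{\widetilde W^{s,p}}\lesssim\tn f_{s,p}.
\]
\end{prop}

We postpone its construction and first show how it yields the main theorems. For the second part we use the following results of Costabel and McIntosh \cite[Theorem 1.1 and Section 4]{CM}, valid on every bounded Lipschitz domain.
\begin{itemize}
\item[a)] There are linear operators $T$ and $Y$, independent of $s$ and $p$, with $dTw+Tdw=w-Yw$ for forms $w$ supported in $\Ob$. The operator $T$ is bounded from $\widetilde W^{s,p}$ to $\widetilde W^{s+1,p}$, and $Y$ is continuous from $\widetilde W^{s,p}$ to the smooth forms on $\R^n$ supported in $\Ob$.
\item[b)] The space $d\widetilde W^{1,2}$ has finite codimension in the closed forms of $\widetilde W^{0,2}$. Every closed form in $L^2(\Omega)$ is the sum of an element of $dW^{1,2}$ and a smooth closed form.
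\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main} ii)]
By b), the space $d\widetilde W^{1,2}$ is closed in $L^2(\Omega)$. Any form that annihilates it under the pairing in \eqref{global} is closed, and by b) is an $L^2$ limit of smooth closed forms. Hence every $L^2$ form $g$ satisfying \eqref{global} has a potential in $\widetilde W^{1,2}$. Let $S_0g$ be the potential of least norm; the operator $S_0$ is linear and bounded.

Put $\rho=f-dUf$. This form satisfies \eqref{global}, so it is closed in $\R^n$ and $\rho=dT\rho+Y\rho$. It follows that $Y\rho$ satisfies \eqref{global} as well. Applying a) to $w=S_0Y\rho$ and then taking $d$, we obtain $Y\rho=dw=d(TY\rho+Yw)$. Therefore
\[
\RR f=Uf+(T+TY+YS_0Y)(f-dUf)
\]
satisfies $d\RR f=f$. The second term lies in $\widetilde W^{s+1,p}$, and so has zero trace. The bound follows from a) and Proposition~\ref{prop:U}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
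Under the stated condition, Theorem~\ref{thm:main} describes $X^{s,p}\Lambda^k$ by \eqref{global} and the vanishing of bounded trace operators, with norm equivalent to $\|\cdot\|_{s,p}$.

Conversely, let $k=n$, and let $(\sigma,\nu)$ be essential with $s=\nu+c(\sigma)/p$. Choose $P\in\HH_{\sigma,\nu}\cap I_\sigma^+$ with $P\notin I_\sigma$. Let $\psi(z)$ be a nonzero smooth function with compact support in the relative interior of $\sigma$, with $\psi=1$ if $\sigma$ is a vertex. Let $\chi(y)$ equal one near zero and be supported in a ball so small that $\Ob\cap\supp(\chi\psi)\subset\st\sigma$. Put
\[
f_j=\psi(z)\chi(2^jy)P(y),\qquad f^{(m)}=f_0-\frac1m\sum_{j=1}^mf_j .
\]
Since $\|\partial^\alpha f_j\|_{(h_j)}\lesssim h_j^{s-|\alpha|}$, Lemma~\ref{lem:sum} gives $\|f^{(m)}-f_0\|_{s,p}\lesssim m^{1/p-1}$, which tends to zero.

The form $f^{(m)}$ vanishes near $\sigma$ and near every simplex that does not contain $\sigma$. If $\tau\in\Sx$ and $\tau\supsetneq\sigma$, it is a smooth multiple of $P\in I_\tau$. Replacing the multiplier by its Taylor polynomials shows that all $L_{\tau,\mu}f^{(m)}$ vanish on $\tau$. Thus $\tn{f^{(m)}}_{s,p}<\infty$.

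On the other hand, near $\sigma$ the function $L_{\sigma,\nu}f_0$ is $\psi$ times a nonzero constant vector, so $|f_0|_{L_{\sigma,\nu},\sigma}=\infty$. We correct the mean values by multiples of a fixed smooth form with compact support in $\Omega$. This gives a sequence in the range whose limit is not in the range.
\end{proof}

It remains to construct $U$. At each scale we project $F_j$ locally onto the ideals, blend the projections, and correct the result so that it is closed near the boundary.

\begin{proof}[Proof of Proposition~\ref{prop:U}]
Write $A=\tn f_{s,p}$.

\emph{Step 1: the partitions of unity.}
For $j\ge-1$, let $\Xi_j$ be a maximal subset of $\partial\Omega$ with mutual distances at least $h_j$. Points of different levels are regarded as distinct. Choose $\chi_\xi\in C_c^\infty(B(\xi,3h_j))$, $\xi\in\Xi_j$, with $|\partial^\alpha\chi_\xi|\lesssim h_j^{-|\alpha|}$ and $\sum_{\xi\in\Xi_j}\chi_\xi=1$ on $\Omega_{h_j}$.

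Let $\sigma_\xi$ be spanned by the vertices $v$ with $\lambda_v(\xi)>9\ell h_j$. By the choice of $h_0$, this is a nonempty face of the carrier of $\xi$, so $\sigma_\xi\in\Sx$. Moreover, $\Ob\cap\supp\chi_\xi\subset\st\sigma_\xi$. Discarding the other barycentric coordinates of $\xi$ and normalizing gives a point $x_\xi\in\sigma_\xi$ with $|x_\xi-\xi|\lesssim h_j$.

We call $\xi\in\Xi_j$ and $\xi'\in\Xi_j\cup\Xi_{j-1}$ neighbors if the supports of $\chi_\xi$ and $\chi_{\xi'}$ meet. Each point occurs in a bounded number of such pairs. For neighbors we have $|\xi-\xi'|\le9h_j$, so $\sigma_{\xi'}$ is also a face of the carrier of $\xi$. Hence $\sigma_\xi$ and $\sigma_{\xi'}$ span a simplex $\sigma_{\xi\xi'}\in\Sx$, and its star contains $\Ob\cap\supp\chi_\xi\cap\supp\chi_{\xi'}$.

\emph{Step 2: the local projections.}
For $\xi\in\Xi_j$, put $H_\xi=\Pi_{\sigma_\xi,x_\xi,j}F_j$ and
\[
\eta_\xi(R)=\big([F_j-H_\xi]_{j,R}+h_j[dH_\xi]_{j,R}+[\Delta_jF]_{j,R}\big)(x_\xi).
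\]
At level $-1$ we set $H_\xi=0$ and $\eta_\xi=0$. We claim that for every $R$,
\begin{equation}\label{eta}
\sum_{j\ge0}\sum_{\xi\in\Xi_j}h_j^{n-sp}\,\eta_\xi(R)^p\lesssim A^p .
\end{equation}

Let $Z_\sigma$ be the space of closed forms in $I_\sigma^k$. It is defined by the vanishing on $\sigma$ of all $L_{\sigma,\nu}P$ and all $\partial^\alpha dP$. Since $df=0$ in $\Omega$, we have $|f|_{\partial^\alpha d,\sigma}=0$. Proposition~\ref{prop:transfer} therefore gives $N^s_\sigma(e_{j,R}(Z_\sigma))\lesssim A$ for every $R$.

For $\sigma=\sigma_\xi$, $\Pi=\Pi_{\sigma,x_\xi,j}$, and any $P\in Z_\sigma$,
\[
F_j-H_\xi=(F_j-P)-\Pi(F_j-P),\qquad dH_\xi=d\,\Pi(F_j-P).
\]
By \eqref{Pi} and Cauchy's estimates, there is an $R'$ such that
\[
\eta_\xi(R)\lesssim e_{j,R'}(Z_\sigma)(x)+[\Delta_jF]_{j,R'}(x),\qquad x\in\sigma\cap B(x_\xi,h_j).
\]
For fixed $j$ and $\sigma$, these subsets of $\sigma$ have bounded overlap and measure comparable to $h_j^{n-c(\sigma)}$. Integrating over them and using Lemma~\ref{lem:N}, we obtain \eqref{eta}.

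If $\xi\in\Xi_j$ and $\xi'$ are neighbors, then $H_\xi-H_{\xi'}$ belongs to the closure of $I_{\sigma_{\xi\xi'}}$, because the ideals increase with the simplex. By the triangle inequality, for a suitable $R'$,
\begin{equation}\label{diff}
[H_\xi-H_{\xi'}]_{j,R}(x_\xi)\le\eta_\xi(R)+\eta_{\xi'}(R').
\end{equation}

\emph{Step 3: blending.}
Let $g_j=\sum_{\xi\in\Xi_j}\chi_\xi H_\xi$, so that $g_{-1}=0$. On $\Omega_{h_j}$, $j\ge0$, we have
\begin{align*}
g_j-g_{j-1}&=\sum_{\xi\in\Xi_j}\sum_{\xi'\in\Xi_{j-1}}\chi_\xi\chi_{\xi'}(H_\xi-H_{\xi'}),\\
dg_j&=\sum_{\xi\in\Xi_j}\chi_\xi\,dH_\xi
+\sum_{\xi,\xi'\in\Xi_j}\sum_{l=1}^n\chi_{\xi'}\,\partial_l\chi_\xi\;dx_l\wedge(H_\xi-H_{\xi'}).
\end{align*}
The closures of the ideals are preserved by $d$ and by multiplication with $dx_l$. Lemma~\ref{lem:split} therefore applies to each term, with $x_0=x_\xi$ and $\sigma=\sigma_\xi$ or $\sigma_{\xi\xi'}$. In the last sum we use the cutoff function $h_j\chi_{\xi'}\partial_l\chi_\xi$. Adding the results, we obtain admissible forms such that
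\[
g_j-g_{j-1}=a_j+db_j,\qquad dg_j=a_j'+db_j'\qquad\text{on }\Omega_{h_j}.
\]
By \eqref{eta}, \eqref{diff}, and bounded overlap,
\[
(a_j)\in\LL^s(A),\quad(b_j)\in\LL^{s+1}(A),\quad(a_j')\in\LL^{s-1}(A),\quad(b_j')\in\LL^s(A).
\]

\emph{Step 4: correction and summation.}
The form $dg_j$ is closed. Lemma~\ref{lem:prim} gives $\epsilon_1>0$ and admissible $k$ forms $(r_j)\in\LL^s(A)$ with $dr_j=dg_j$ on $\Omega_{\epsilon_1h_j}$. If $k=n$, we simply take $r_j=0$. Put $r_{-1}=0$. On $\Omega_{\epsilon_1h_j}$, the form
\[
(a_j-r_j+r_{j-1})+db_j=(g_j-r_j)-(g_{j-1}-r_{j-1})
\]
is closed. A second application of Lemma~\ref{lem:prim} gives $\epsilon_2>0$ and admissible potentials $(v_j)\in\LL^{s+1}(A)$ of these forms on $\Omega_{\epsilon_2h_j}$. The sum telescopes:
\begin{equation}\label{tele}
\sum_{i=0}^jdv_i=g_j-r_j\quad\text{on }\Omega_{\epsilon_2h_j}.
\end{equation}

Define $Uf=\sum_{j\ge0}v_j$. By Lemma~\ref{lem:sum}, the series converges in $W^{s+1,p}$ and $\|Uf\|_{s+1,p}\lesssim A$. The sum is admissible by continuity of the trace. Each step is linear in $f$, and no choice has depended on $s$ or $p$.

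\emph{Step 5: the remainder.}
The form $\rho=f-dUf$ satisfies $\|\rho\|_{s,p}\lesssim A$. We show that
\begin{equation}\label{flat}
\|\delta^{|\alpha|-s}\partial^\alpha\rho\|_{L^p(\Omega)}\lesssim A,\qquad|\alpha|\le s .
\end{equation}
Only the case $|\alpha|<s$ and the layers $D_j=\Omega_{\epsilon_2h_j}\setminus\Omega_{\epsilon_2h_{j+1}}$, $j\ge0$, need to be considered. There is a fixed $j_0$ such that $v_i$ vanishes near $D_j$ for $i>j+j_0$. By \eqref{tele}, we have on $D_j$
\[
\rho=(F-F_j)+\sum_{\xi\in\Xi_j}\chi_\xi(F_j-H_\xi)+r_j-\sum_{i=j+1}^{j+j_0}dv_i .
\]
We estimate $\sum_jh_j^{(|\alpha|-s)p}\|\partial^\alpha\rho\|^p_{L^p(D_j)}$ term by term. For the first term we use \eqref{tail} and the disjointness of the layers, and for the second \eqref{eta} and Cauchy's estimates. The last two are controlled because $(r_j)$ and $(dv_j)$ belong to $\LL^s(A)$. This proves \eqref{flat}.

Write $s=m+\theta$, with $m$ an integer and $0\le\theta<1$. Multiply $\rho$ by cutoff functions that vanish on $\Omega_h$, equal one outside $\Omega_{2h}$, and have derivatives of order $l$ bounded by a constant times $h^{-l}$. By \eqref{flat}, the products converge to $\rho$ in $W^{m,p}$ as $h\to0$. Hence the extension of $\rho$ by zero is in $W^{m,p}(\R^n)$.

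If $\theta>0$ and $|\alpha|=m$, the additional part of the Slobodeckij seminorm of this extension is a multiple of
\[
\int_\Omega|\partial^\alpha\rho(x)|^p\int_{\R^n\setminus\Omega}\frac{dx'}{|x-x'|^{n+\theta p}}\,dx
\lesssim\int_\Omega\delta^{-\theta p}|\partial^\alpha\rho|^p\lesssim A^p .
\]
Thus $\rho\in\widetilde W^{s,p}$, with the required bound.
\end{proof}

\end{document}
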